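\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\tint}{{\textstyle\int}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ct}{ct}

\begin{document}

\title{Rational recursion operators for integrable evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

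\begin{abstract}
\noindent
A scalar evolution equation $u_t=F(x,u,u_1,\dots,u_n)$, $n\geq2$, is called integrable if it has symmetries of arbitrarily high order. Such an equation is known to have a formal recursion operator. We prove that it always has a recursion operator of positive order which is a rational pseudodifferential operator. If the canonical conserved densities have unbounded order, this operator can be chosen weakly non-local, and it is the ratio of two compatible weakly non-local Poisson structures. In this case the equation is, up to a symmetry of order at most one, the first member of an infinite Lenard--Magri hierarchy. Nothing is assumed about the form of $F$.
\end{abstract}

\section{Introduction}

Let $\mc K$ be a field of differential functions in one variable $u$, with total derivative $\partial$ (see Section \ref{sec:2}), and let $F\in\mc K$ have order $n\geq2$. Denote by $D_F$ the Fr\'echet derivative of $F$, and by $X_F$ the time derivative defined by the equation
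\begin{equation}\label{eq:main}
u_t=F(x,u,u_1,\dots,u_n).
\end{equation}
A \emph{symmetry} of \eqref{eq:main} is an element $G\in\mc K$ such that $X_FG=D_FG$. The equation is \emph{integrable} if it has symmetries of arbitrarily high order. A \emph{recursion operator} [Olv77] is a pseudodifferential operator $\mc R$ such that $X_F(\mc R)=[D_F,\mc R]$.

Ibragimov and Shabat [IS80] showed that an integrable equation has a recursion operator of order one in $\mc K((\partial^{-1}))$. It produces a sequence of conserved densities, called canonical, on which the existing classifications are based [MSS91], [MS12]. However, a formal series in $\partial^{-1}$ cannot be applied to a function. A rational pseudodifferential operator $H\in\mc K(\partial)$ can: it has a minimal fractional decomposition $H=AB^{-1}$ [CDSK12], and one says that $H$ \emph{takes} $\xi$ to $P$ if $\xi=B\varphi$ and $P=A\varphi$ for some $\varphi\in\mc K$. This is the basis of the theory of non-local Poisson structures and of the Lenard--Magri scheme [Mag78], [DSK13], and of the theory of rational recursion operators [Car17].

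In these works the operators are given, and the hierarchy is deduced from them. The scope of the theory depends on the converse question: does every integrable equation come from rational operators? So far such operators have been computed one equation at a time, for members of classification lists. These lists cover the homogeneous polynomial equations [SW98] and the equations of order $2$, $3$ and $5$ with constant separant [MS12]; see [BM16] for partial results beyond them. As far as we know, there was no general existence theorem. We prove the following two.

\begin{theorem}\label{th:A}
Every integrable equation \eqref{eq:main} has a recursion operator of positive order in $\mc K(\partial)$.
\end{theorem}

An operator is \emph{weakly non-local} [MN01] if it is the sum of a differential operator and finitely many terms $\alpha\,\partial^{-1}\circ\beta$, with $\alpha,\beta\in\mc K$.

\begin{theorem}\label{th:B}
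Suppose that \eqref{eq:main} is integrable and that the variational derivatives of its canonical densities have unbounded order. Then there exist:
\begin{enumerate}[$(i)$]
\item a weakly non-local recursion operator $\mc R$ of positive order;
\item compatible weakly non-local Poisson structures $H\neq0$ and $\mc RH$, both preserved by \eqref{eq:main};
\item commuting symmetries $P_0,P_1,\dots$ and conserved functionals in involution $\tint h_0,\tint h_1,\dots$, spanning infinite-dimensional spaces, such that $H$ takes $\delta h_j/\delta u$ to $P_j$, $\mc RH$ takes $\delta h_j/\delta u$ to $P_{j+1}$, and $F-P_0$ has order at most one.
\end{enumerate}
\end{theorem}

The assumption of Theorem \ref{th:B} separates equations like KdV from equations like Burgers. It cannot be omitted, since an equation of even order preserves no non-zero Poisson structure. Maltsev and Novikov [MN01] expected the higher Poisson structures of integrable equations to be weakly non-local, and Sergyeyev [Ser05] proved this when a suitable weakly non-local recursion operator is given. Here both are obtained from the symmetries alone. We do not treat systems, or equations and symmetries depending explicitly on $t$.

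The proof starts from the formal high-frequency solutions of the linearized equation. Their interactions are series of rational functions of the wave numbers, and symmetries of high order restrict the poles of these functions (Sections \ref{sec:3} and \ref{sec:4}). If a certain cubic residue vanishes, a rational recursion operator is found directly (Section \ref{sec:5}). Otherwise the residues define an action of a twisted loop algebra of $\mf{sl}_2$ or $\mf{sl}_3$ (Section \ref{sec:6}). The recursion operators are then the scalars which preserve the stabilizer of a point (Section \ref{sec:7}), and the Poisson structures come from the Killing form (Section \ref{sec:8}).

Several ingredients have a history. The study of resonances goes back to Zakharov and Schulman [ZS80], and its arithmetic side to Beukers, Sanders and Wang [BSW98], [SW98]. For the KdV-type hierarchies the loop algebra action is that of [DJKM82]. The idea that a lattice in a simple loop algebra has many multipliers is due to Ostapenko [Ost92]; see also [Ab21].

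\section{Some preliminaries on formal recursion operators}\label{sec:2}

Throughout, $\mc K$ is an algebraically closed field containing $\mb C$ and elements $u=u_0,u_1,\dots$. It carries commuting $\mb C$-linear derivations $\partial/\partial x$, $\partial/\partial u_i$, which act on the $u_j$ in the usual way. We assume that each element is killed by all but finitely many $\partial/\partial u_i$, and that the kernel of $\partial=\partial/\partial x+\sum u_{i+1}\partial/\partial u_i$ is $\mb C$. An example is the algebraic closure of the field of meromorphic germs at a point of the jet space.

For $f\in\mc K$ put $D_f=\sum(\partial f/\partial u_i)\partial^i$, $X_f=\sum(\partial^if)\,\partial/\partial u_i$ and $\delta f/\delta u=D_f^*(1)$. The order of $f$ is that of $D_f$. We write $f''$, $f'''$ for the higher Fr\'echet derivatives.

For $U\in\mc K((\partial^{-1}))$, let $U_+$ be its differential part, $U_-=U-U_+$, and $\res U$ the coefficient of $\partial^{-1}$. We have $\res U^*=-\res U$, and
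\begin{equation}\label{eq:tail}
\res(\alpha\,\partial^{-1}\circ\beta\, Q^*)=\alpha\,Q(\beta),\qquad Q\in\mc K[\partial].
\end{equation}
The residues $\res(UQ^*)$, $Q\in\mc K[\partial]$, determine $U_-$. By the Wronskian criterion, if $\sum\alpha_s\partial^{-1}\circ\beta_s=0$ and the $\beta_s$ are linearly independent over $\mb C$, then all $\alpha_s=0$.

Fix an integrable equation \eqref{eq:main}. Put $X=X_F$, $L=D_F$, and choose $\rho$ with $\rho^{-n}=\partial F/\partial u_n$. By [IS80], [MSS91], there is a recursion operator $R=\rho^{-1}\partial+\cdots$ in $\mc K((\partial^{-1}))$. Then $f(R)$ is a recursion operator for every $f\in\mb C((k^{-1}))$. We have to find $f$ of positive degree for which $f(R)$ is rational.

Let $\psi=\psi(k)$ be a symbol with
$$\partial\psi=\chi\psi,\qquad \chi(k)=\sum_{j\geq-1}\chi_jk^{-j}\in\mc K((k^{-1})),\qquad\chi_{-1}=\rho .$$
Since $\partial$ is invertible on $\mc K((k^{-1}))\psi$, pseudodifferential operators act on this space. The map $U\mapsto U\psi$ is a bijection, which takes order to degree in $k$. There is a unique $\chi$ such that $R\psi=k\psi$, and its coefficients are the \emph{canonical densities} (cf.\ [MS12]). The same recursion shows that if $R\varphi=\mu\varphi$, where $\mu$ is a series with constant coefficients and $\partial\varphi/\varphi$ has degree one, then $\partial\varphi/\varphi=\chi(\mu)$.

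Put $\gamma_j=\delta\chi_j/\delta u$. We are free to change the parameter $k$, replacing $R$ by $R+c_0+c_1R^{-1}+\cdots$ with $c_i\in\mb C$. This does not change the span of the $\gamma_j$. For a symmetry $G$ put $\theta_G=D_G\psi/\psi$, and let $\theta=\theta_F$.

\begin{lemma}\label{lem:theta}
(a) $X\chi=\partial\theta$. Hence, letting $X\psi=L\psi$, the derivations $X$ and $\partial$ commute on $\mc K((k^{-1}))\psi$.

(b) For every symmetry $G$, the terms of degree $\geq2$ in $\theta_G$ form a polynomial $\omega_G\in\mb C[k]$. In other words, $D_G-\omega_G(R)$ has order at most one.
\end{lemma}

\begin{proof}
If we let $X\psi=\theta\psi$, then $[X,\partial]$ is multiplication by $\eta=X\chi-\partial\theta$. Apply $X$ to $R\psi=k\psi$ and use $X(R)=[L,R]$. Only the terms linear in $\eta$ survive, and they have the form $(\rho^{-1}\eta+\text{lower terms})\psi$. Hence $\eta=0$.

Differentiating $XG=LG$ in the direction $\psi$, we get $(X-L)(\theta_G\psi)=F''(\psi,G)$, which has degree at most $n$. If $\partial\theta_G$ is non-zero of degree $e$, the left side has degree $n-1+e$. Hence $e\leq1$.
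\end{proof}

Let $\Res$ denote the coefficient of $k^{-1}$. The adjoint wave function $\psi^*\in\mc K((k^{-1}))\psi^{-1}$ is defined by $\Res\,(U\psi)\psi^*=\res U$ for all $U$. It has degree $0$. Applying $\partial$ and $X$ to the definition, one obtains the usual identities (cf.\ [Dic03])
\begin{equation}\label{eq:dual}
\Res\,(U\psi)(V\psi^*)=\res(UV^*),\qquad X\psi^*=-L^*\psi^*,
\end{equation}
for all pseudodifferential operators $U,V$.

\section{Interaction of formal waves}\label{sec:3}

By a \emph{series} in $k_1,\dots,k_d$ we mean a formal sum $s=\sum_{e\leq e_0}s_e$, where $s_e\in\mc K\otimes_{\mb C}\mb C(k_1,\dots,k_d)$ is homogeneous of degree $e$. It is \emph{regular} along a hypersurface if no $s_e$ has a pole there. Its \emph{polar part} is its class modulo regular series, and the degree of the polar part is the largest $e$ for which $s_e$ has a pole. The pole along a hyperplane $l=0$ is \emph{simple} if $ls$ is regular. A series is \emph{Laurent} if all $s_e$ are Laurent polynomials, and \emph{constant} if its coefficients lie in $\mb C$. We use the same words for $s\psi_1\cdots\psi_d$, where $\psi_i=\psi(k_i)$.

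If $s$ is regular along $k_2=rk_1$, and $\tau(k)=rk+\cdots$ is a constant series, we can substitute $k_2=\tau(k_1)$ by Taylor's formula. We write $s|_{k_2\gg k_1}$ for the expansion of all components in the indicated domain. By the residue theorem, for $d=2$,
\begin{equation}\label{eq:resthm}
\Res_{k_2}\big(s|_{k_2\gg k_1}-s|_{k_1\gg k_2}\big)=\sum_{r\neq0}\Res_{k_2=rk_1}s .
\end{equation}

Put $p_m=\sum k_i^m-(\sum k_i)^m$. On $s\psi_1\cdots\psi_d$ the operator $X-L$ acts as multiplication by $p_n$, plus terms of smaller degree. For $d\geq2$ we have $p_n\neq0$, so $X-L$ is invertible by the geometric series. Thus there are unique series $w_{12}$, $w_{123}$, which are symmetric, such that
\begin{equation}\label{eq:w}
\begin{aligned}
(X-L)w_{12}&=F''(\psi_1,\psi_2),\\
(X-L)w_{123}&=\textstyle\sum F''(w_{ij},\psi_l)+F'''(\psi_1,\psi_2,\psi_3).
\end{aligned}
\end{equation}
The sum is over the three splittings of $\{1,2,3\}$. Let $w_i=\psi_i$, and let $\epsilon_1,\epsilon_2,\epsilon_3$ be commuting variables with $\epsilon_i^2=0$. Then \eqref{eq:w} says that $\tilde u=u+\sum_{I\neq\emptyset}w_I\prod_{i\in I}\epsilon_i$ satisfies $X\tilde u=F(\tilde u)$.

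These series have a second description. Put
$$B_j=\partial^{-1}\circ D_{\chi_j}=B_j^++\partial^{-1}\circ\gamma_j,\qquad B(k)=\sum B_jk^{-j},$$
where $B_j^+$ is a differential operator. Let $\Psi_i=\Psi(k_i)$ be the derivation defined by
$$\Psi_if=D_f\psi_i\quad(f\in\mc K),\qquad\Psi_i\psi(k)=\psi(k)\,B(k)\psi_i .$$
It commutes with $\partial$ and with $X$, because $X\psi_i=L\psi_i$ and $\partial$ is injective on $\mc K((k_i^{-1}))\psi_i$. Introduce the symmetric series $v_j=\partial^{-1}\big(\chi_j''(\psi_1,\psi_2)+D_{\chi_j}w_{12}\big)$. Equivalently,
\begin{equation}\label{eq:v}
v_j=\Psi_1(B_j^+)\psi_2+B_j^+w_{12}+\partial^{-1}(\gamma_jw_{12})+\partial^{-1}(\psi_2D_{\gamma_j}\psi_1).
\end{equation}

\begin{lemma}\label{lem:exp}
We have $w_{12}|_{k_2\gg k_1}=\Psi_1\psi_2$ and $v_j|_{k_2\gg k_1}=\Psi_1(B_j\psi_2)$. Moreover,
\begin{align}
w_{123}|_{k_1,k_2\gg k_3}&=\Psi_3w_{12},\label{eq:small}\\
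w_{123}|_{k_3\gg k_1,k_2}&=\Big(\sum v_jk_3^{-j}+B(k_3)\psi_1\cdot B(k_3)\psi_2\Big)\psi_3 .\label{eq:large}
\end{align}
\end{lemma}

\begin{proof}
The elements $\Psi_1\psi_2$ and $\Psi_1\Psi_2\psi_3$ solve \eqref{eq:w} in the iterated Laurent series $\mc K((k_1^{-1}))\cdots((k_d^{-1}))\psi_1\cdots\psi_d$. Give $k_1^{a_1}\cdots k_d^{a_d}$ the multidegree $(a_d,\,a_d+a_{d-1},\dots)$. Since $X\psi_d=L\psi_d$, every monomial occurring in the operator $X-L$ has multidegree componentwise at most that of $k_d^{n-1}k_{d-1}$, and this monomial has coefficient $-n$.

Hence $X-L$ is injective on iterated Laurent series. Also, the geometric series for $(X-L)^{-1}$ keeps multidegrees bounded above, so the expansions of $w_{12}$ and $w_{123}$ for $k_d\gg\dots\gg k_1$ are iterated Laurent series. They are therefore equal to $\Psi_1\psi_2$ and $\Psi_1\Psi_2\psi_3$. The formula for $v_j$ follows. In \eqref{eq:small} and \eqref{eq:large} the two sides agree after a further expansion for $k_2\gg k_1$.
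\end{proof}

The higher symmetries enter through the next lemma. The sign $\approx$ means that the degree of the difference is bounded above by a number \emph{independent of $G$}.

\begin{lemma}\label{lem:key}
For every symmetry $G$,
\begin{align}
\big(\omega_G(k_1)+\omega_G(k_2)-D_G\big)w_{12}&\approx G''(\psi_1,\psi_2),\label{eq:k2}\\
\big(\textstyle\sum_i\omega_G(k_i)-D_G\big)w_{123}&\approx\textstyle\sum G''(w_{ij},\psi_l)+G'''(\psi_1,\psi_2,\psi_3).\label{eq:k3}
\end{align}
\end{lemma}

\begin{proof}
The $\mc K$-linear derivation $\delta$ given by $\delta\psi_i=\omega_G(k_i)\psi_i$ commutes with $\partial$ and $X$. So $\delta\tilde u$ solves the linearization of \eqref{eq:main} at $\tilde u$, and so does $G(\tilde u)$. Let $E_I$ be the coefficient of $\prod_{i\in I}\epsilon_i$ in $\delta\tilde u-G(\tilde u)$. Then $E_\emptyset=-G$ has degree $0$, and $E_i$ has degree at most $1$ by Lemma \ref{lem:theta}(b). For $|I|\geq2$, the series $(X-L)E_I$ is obtained from the $E_J$, $J\subsetneq I$, by operators independent of $G$. By induction, $E_I\approx0$. This is the assertion.
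\end{proof}

\section{Resonances}\label{sec:4}

Let $\zeta=e^{2\pi i/3}$. We shall use the following consequence of the Skolem--Mahler--Lech theorem [Lec53] and the Vandermonde determinant. Let $a_i,\lambda_i$ be finitely many non-zero elements of a field of characteristic $0$, and suppose that $\sum a_i\lambda_i^m=0$ for infinitely many $m\geq0$. Then for some $M\geq1$ each $\lambda_i^M$ equals $\lambda_j^M$ for some $j\neq i$.

\begin{lemma}\label{lem:loc}
Apart from $k_i=0$, the poles of $w_{12}$ and $w_{123}$ lie on the hyperplanes $k_j=rk_i$ with $r\in\{-1,\zeta,\zeta^2\}$. If $w_{12}$ has a pole on $k_2=-k_1$ (resp.\ on $k_2=\zeta k_1$), then all large orders of symmetries are odd (resp.\ coprime to $6$).
\end{lemma}

\begin{proof}
Suppose that $w_I$ has a pole along an irreducible hypersurface $\Sigma$ on which the right side of \eqref{eq:k2}, resp.\ \eqref{eq:k3}, is regular. Let $e$ be the degree of the polar part, and let $G$ have large order $m$. The component of degree $m+e$ in Lemma \ref{lem:key} shows that $p_m$ vanishes on $\Sigma$. This happens for infinitely many $m$.

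The right side of \eqref{eq:k2} is Laurent. So let $\Sigma$ be a line $k_2=rk_1$ with $r\neq0$. Either $r=-1$, or $1=r^M=(1+r)^M$, which gives $r=\zeta^{\pm1}$. The equation $1+r^m=(1+r)^m$ then gives the conditions on $m$.

For $w_{123}$, suppose that $\Sigma$ is not in the list. Two of $k_1,k_2,k_3$ have constant ratio on $\Sigma$, say $k_2=rk_1$. Then $k_3/k_1$ is not constant, so $k_3^M=(k_1+k_2+k_3)^M$ on $\Sigma$. This forces $r=-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\lambda$ be a polynomial in $k_2$ whose coefficients are constant series in $k_1^{-1/2}$, and let $r\in\{-1,\zeta,\zeta^2\}$. If $\lambda w_{12}$ is regular along $k_2=rk_1$, then so is $\lambda w_{123}$.
\end{lemma}

\begin{proof}
By \eqref{eq:small}, the expansion of $\lambda w_{123}$ for small $k_3$ is $\Psi_3(\lambda w_{12})$, which is regular. By Lemma \ref{lem:loc}, the only factors of the denominators which vanish at $(1:r:0)$ are $k_2-rk_1$ and $k_3$. Hence this expansion is injective on polar parts.
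\end{proof}

\begin{lemma}\label{lem:iota}
If $w_{12}$ has a pole on $k_2=-k_1$, there is a constant series $\iota(k)=-k+\cdots$ such that $\iota\circ\iota=\mathrm{id}$ and $(k_2-\iota(k_1))w_{12}$ is regular along this line.
\end{lemma}

\begin{proof}
Let $\pi$ be the polar part and $e$ its degree. Fix $p>0$, and take a symmetry $G$ of large order $m$ with $\omega_G$ monic. On the coefficient of $\psi_1\psi_2$, the operator $\partial$ acts as $\rho(k_1+k_2)$ plus terms of degree $\leq0$. So each term of degree $>m+e-p$ in $D_G\pi$ contains more than $m-p$ factors $k_1+k_2$, and is regular for large $m$. By \eqref{eq:k2}, the polar part $(\omega_G(k_1)+\omega_G(k_2))\pi$ has degree at most $m+e-p$.

Put $\kappa=\omega_G^{1/m}=k+\cdots$, and let $\iota_G(k)=\kappa^{-1}(-\kappa(k))$, which is an involution. Since $m$ is odd, $\omega_G(k_1)+\omega_G(k_2)$ is the product of $k_2-\iota_G(k_1)$ and a series of degree $m-1$ which is invertible along our line. Hence $(k_2-\iota_G(k_1))\pi$ has degree at most $e+1-p$. It follows that $\iota_G-\iota_{G'}$ has degree at most $1-p$ for any two such symmetries. So the $\iota_G$ converge as $m\to\infty$, and the limit is the required $\iota$.
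\end{proof}

\begin{lemma}\label{lem:tau}
Suppose that $w_{12}$ has a pole on $k_2=\zeta k_1$. Then it has a pole on $k_2=-k_1$, and there is a constant series $\tau(k)=\zeta k+\cdots$, of order $3$ under composition and commuting with $\iota$, such that $(k_2-\tau(k_1))w_{12}$ is regular along $k_2=\zeta k_1$. Its value at $k_1=k$, $k_2=\tau(k)$ has logarithmic derivative $\chi(\tau^{-1}\iota(k))$.
\end{lemma}

\begin{proof}
Let $\pi$ be the polar part. Put $k=k_1$, $\varepsilon=k_2/k-\zeta$ and $s=(R-k_1-k_2)/k$. As $k_1+k_2\neq0$ on our line, $R$ acts on polar parts. The operator $s$ lowers the degree, and $\varepsilon$ is nilpotent on each homogeneous component. So the ring $\mc O=\mb C[[\varepsilon,s,k^{-1}]]$ acts on polar parts.

Let $G$ have large order $m$, with $\omega_G$ monic. By \eqref{eq:k2} and Lemma \ref{lem:theta}(b), the element
$$\Pi_G=k^{-m}\big(\omega_G(k_1)+\omega_G(k_2)-\omega_G(R)\big)\in\mc O$$
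maps $\pi$ to a polar part of degree at most $\mathrm{const}-m$. Modulo $k^{-1}$ we have $\Pi_G=1+a^m-b^m$, where $a=\zeta+\varepsilon$ and $b=1+\zeta+\varepsilon+s$. In the coordinates $a=\zeta e^\alpha$, $b=(1+\zeta)e^\beta$, the curve $1+a^m=b^m$ is
$$\beta=q\alpha+\tfrac m2\,q(1-q)\alpha^2+\cdots,\qquad q=\zeta^m/(1+\zeta^m)\neq0,1 .$$
Two such curves with different $m$ meet with multiplicity at most $2$. Hence $\mc O/(\Pi_G,\Pi_{G'})$ is generated over $\mb C[[k^{-1}]]$ by $1$ and $\varepsilon$.

Letting both orders tend to infinity, we see that $\mc O\pi$ lies in the closure of the $\mb C((k^{-1}))$-span $\mc V$ of $\pi$ and $\varepsilon\pi$. Being finite-dimensional over a complete field, $\mc V$ is closed. So $k_2$ and $R$ act on $\mc V$. Over $\mb C((k^{-1/2}))$ they have a common eigenvector $\lambda\pi$, where $\lambda$ is a polynomial in $k_2$. The eigenvalues have the form $\tau(k)=\zeta k+\cdots$ and $\mu(k)=(1+\zeta)k+\cdots$. Thus $(k_2-\tau(k_1))\lambda w_{12}$ is regular, and its value $\varphi\neq0$ at $k_2=\tau(k_1)$ satisfies $R\varphi=\mu\varphi$. Therefore $\partial\varphi/\varphi=\chi(\mu)$.

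By Lemma \ref{lem:transfer}, $(k_2-\tau(k_1))\lambda w_{123}$ is regular along $k_2=\zeta k_1$. By \eqref{eq:small}, its value at $k_2=\tau(k_1)$ has the expansion $\Psi_3\varphi=\varphi B(\mu)\psi_3$. This value is therefore
\begin{equation}\label{eq:double}
\frac{\varphi}{\psi(\mu)}\;w_{12}(\mu(k_1),k_3).
\end{equation}
Since $\zeta(1+\zeta)=-1$, the series \eqref{eq:double} has a pole on $k_3=-k_1$. Now the only hyperplanes of Lemma \ref{lem:loc} through the point $(1:\zeta:-1)$ are $k_2=\zeta k_1$ and $k_3=-k_1$. So $w_{123}$ has a pole on $k_3=-k_1$. By Lemma \ref{lem:transfer}, $w_{12}$ has a pole on $k_2=-k_1$, and the factor $k_3-\iota(k_1)$ removes the pole of \eqref{eq:double}.

This means that $k_2-\iota\mu^{-1}(k_1)$ kills $\pi$. Hence $\dim\mc V=1$, we can take $\lambda=1$, the series $\tau$ and $\mu$ lie in $\mb C((k^{-1}))$, and $\tau\mu=\iota$.

By the symmetry of $w_{12}$, the corresponding series for the line $k_2=\zeta^2k_1$ are $\tau^{-1}$ and $\mu\tau^{-1}$. The same argument gives $\tau^{-1}\mu\tau^{-1}=\iota$. Substituting $\mu=\tau^{-1}\iota$, we get $\iota\tau^{-1}\iota=\tau^2$. Since $\iota^2=\mathrm{id}$, it follows that $\tau^3=\mathrm{id}$ and $\iota\tau=\tau\iota$.
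\end{proof}

Put $N=6$ if $w_{12}$ has a pole on $k_2=\zeta k_1$, and $N=2$ otherwise. A finite group of formal changes of variable is linearized by averaging. So we change the parameter $k$, and assume from now on that $\iota(k)=-k$ and $\tau(k)=\zeta k$ whenever these series are defined. Put
$$S(k)=\Res_{k_2=-k}w_{12}(k,k_2),\qquad T(k,k_3)=\Res_{k_2=-k}w_{123}(k,k_2,k_3).$$
Thus $S(k)\in\mc K((k^{-1}))\psi(k)\psi(-k)$, and $(X-L)S=0$ by \eqref{eq:w}. Note that $\partial$ does not raise the degree on this space.

\begin{proposition}\label{prop:poles}
\begin{enumerate}[(a)]
\item Apart from $k_i=0$, the series $w_{12}$, $w_{123}$ and $v_j$ have only simple poles. They lie on $k_j=-k_i$ and, if $N=6$, on $k_j=\zeta^{\pm1}k_i$.
\item If $N=6$ and $r=\zeta^{\pm1}$, the residue of $w_{12}$ at $k_2=rk_1$ is non-zero, and its logarithmic derivative is $\chi((1+r)k_1)$.
\item If $S\neq0$, then $\omega_G(k)+\omega_G(-k)\approx0$. If $N=6$, then $\omega_G(k)+\omega_G(\zeta k)-\omega_G(-\zeta^2k)\approx0$. For $G=F$ these relations are equalities.
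\item Apart from $kk_3=0$, the series $T$ has at most simple poles, on the lines $k_3=\epsilon k$ with $\epsilon^N=1$. Write its residues as $t_\epsilon(k)\psi(\epsilon k)$, where $t_\epsilon\in\mc K((k^{-1}))\psi(k)\psi(-k)$. Then $\partial t_\epsilon=Xt_\epsilon=0$. If $N=6$, then $t_\zeta\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) follow from Lemmas \ref{lem:loc}--\ref{lem:tau} and \eqref{eq:large}. For (c), take the residues of \eqref{eq:k2} at $k_2=-k_1$ and at $k_2=\zeta k_1$. For $G=F$, take the residues of \eqref{eq:w} instead. They show that both expressions have degree at most one. They vanish because $\omega_F$ has no terms of degree $\leq1$.

The first assertion of (d) follows from (a), since at most one other polar hyperplane passes through each point $(1:-1:\epsilon)$. The residue of the right side of \eqref{eq:k3} at $k_2=-k_1$ is $G''(S,\psi_3)$, which is Laurent. Take a second residue, at $k_3=\epsilon k$. Using (c), we get
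$$\big(\omega_G(\epsilon k)-D_G\big)\big(t_\epsilon\psi(\epsilon k)\big)\approx0 .$$
If $\partial t_\epsilon$ were non-zero of degree $e$, the left side would have degree $m-1+e$ for $G$ of large order $m$. So $\partial t_\epsilon=0$. The same double residue of \eqref{eq:w} now gives $Xt_\epsilon=0$. Finally, for $N=6$ the double residue of $w_{123}$ at $(1:\zeta:-1)$ is non-zero by \eqref{eq:double}, so $t_\zeta\neq0$.
\end{proof}

\begin{definition}
Equation \eqref{eq:main} is \emph{degenerate} if all $t_\epsilon=0$.
\end{definition}

\section{The degenerate case}\label{sec:5}

In this section the equation is degenerate. Then $N=2$ and $T$ is Laurent.

\begin{lemma}\label{lem:bounded}
The $\gamma_j$ have bounded order, and they are all killed by a non-zero operator $C\in\mc K[\partial]$.
\end{lemma}

\begin{proof}
Since $T$ is Laurent, its two expansions coincide. By \eqref{eq:small} and \eqref{eq:large},
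$$\psi_3\sum_jk_3^{-j}\Res_{k_2=-k}v_j=\Psi_3S(k).$$
The right side has bounded degree in $k$. So the polar parts of the $v_j$ along $k_2=-k_1$ have degree bounded independently of $j$. The same holds for the first three terms of \eqref{eq:v}: the first is regular, the second has residue $B_j^+S$, and the third has degree less than that of $w_{12}$. If $\gamma_j$ has order $p$, the polar part of the last term has degree $p-1$. Hence the $\gamma_j$ have order at most some $p$.

Since $\chi_j$ is conserved, $X\gamma_j+L^*\gamma_j=0$. Take $q\geq p+2n$. Let $\mc K_q$ be the field of elements of order $\leq q$, and let $\mc D$ be the ring of differential operators in $x,u_0,\dots,u_q$ over $\mc K_q$. Let $I\subset\mc D$ be the left ideal killing all $\gamma_j$. The radical of $\mathrm{gr}\,I$ contains the symbols $\xi_i$ of $\partial/\partial u_i$ for $p<i\leq q$. As $n\geq2$, the above equation shows that it also contains $\Theta=\xi_x+\sum_{i<q}u_{i+1}\xi_i$.

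By Gabber's theorem [Gab81], this radical is closed under the Poisson bracket. Since $\{\xi_i,\Theta\}=\xi_{i-1}$, it contains all $\xi_i$ and $\xi_x$. So $\mc D/I$ is finite-dimensional over $\mc K_q$. Therefore the maps $\gamma\mapsto\partial^i\gamma$, $i\geq0$, on the span of the $\gamma_j$ are linearly dependent over $\mc K$.
\end{proof}

\begin{proposition}\label{prop:deg}
There is $\omega=k^n+\cdots\in\mb C((k^{-1}))$ such that $\omega(R)$ is rational.
\end{proposition}

\begin{proof}
Let $Q,Q'\in\mc K[\partial]C$ and $M\in\mc K[\partial]$. By \eqref{eq:tail}, all the operators $B_jQ^*$ are differential. So Lemma \ref{lem:exp} and \eqref{eq:dual} give
$$\Res_{k_2}(Mw_{12})|_{k_1\gg k_2}\,Q\psi^*(k_2)=0,\qquad \Res_{k_1}(Mw_{12})|_{k_2\gg k_1}\,Q'\psi^*(k_1)=0 .$$
The first equality and \eqref{eq:resthm} imply
\begin{equation}\label{eq:jump}
\Res_{k_2}(Mw_{12})|_{k_2\gg k_1}\,Q\psi^*(k_2)=(MS)(k_1)\,(Q\psi^*)(-k_1).
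\end{equation}
By the second equality, $\Res\,(MS)(k)\,(Q\psi^*)(-k)\,(Q'\psi^*)(k)=0$. The product of the last two factors can have any degree $\geq2\ord C$. Hence every non-zero element of $\mc K[\partial]S$ has degree at least $-2\ord C$. These degrees are also bounded above, so $\mc K[\partial]S$ is finite-dimensional over $\mc K$.

Choose $M\neq0$ with $MS=0$. Then \eqref{eq:jump} becomes the operator identity
\begin{equation}\label{eq:opid}
\Res\,\big(Q\psi^*(k)\big)\,M\circ\psi(k)B(k)=0 .
\end{equation}
By Lemma \ref{lem:bounded} the span of the $\gamma_j$ has a finite basis $\{\beta_s\}$. Write $B(k)=B^+(k)+\sum_sf_s(k)\,\partial^{-1}\circ\beta_s$, where the $f_s$ are constant series of degree $\leq1$. The left side of \eqref{eq:opid} has the form $U+\sum\alpha_s\partial^{-1}\circ\beta_s$ with $U$ differential. Hence $U=0$ and all $\alpha_s=0$.

Since the $\chi_j$ are conserved, $\beta_sF=\partial q_s$ for some $q_s\in\mc K$. By Lemma \ref{lem:theta}(a),
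$$\theta(k)=B^+(k)F+\sum_sf_s(k)q_s+\omega(k),$$
where $\omega=k^n+\cdots$ is a constant series. Therefore
$$\res\big(M(L-\omega(R))Q^*\big)=\Res\,(Q\psi^*)\,M\big((\theta-\omega)\psi\big)=UF+\sum\alpha_sq_s=0$$
for all $Q\in\mc K[\partial]C$. So $M(L-\omega(R))C^*$ is a differential operator, and $\omega(R)$ is rational.
\end{proof}

\section{The loop algebra of a non-degenerate equation}\label{sec:6}

From here until the proof of the main theorems, the equation is non-degenerate. Put
$$\mb F=\mb C((k^{-N})),\qquad J=\{j\geq-1\mid\gcd(j,N)=1\}.$$
Let $\mf a\subset\mb C((k^{-1}))$ be the space of series involving only exponents coprime to $N$. It is defined by the relation $\omega(k)+\omega(-k)=0$ together with, if $N=6$, the relation $\omega(k)+\omega(\zeta k)=\omega(-\zeta^2k)$.

By Proposition \ref{prop:poles}(d), $\chi(k)+\chi(-k)$ is the logarithmic derivative of an element of $\mc K((k^{-1}))$. If $N=6$, so is $\chi(k)+\chi(\zeta k)-\chi(-\zeta^2k)$, by part (b). Hence $\chi_0=\partial a_0/a_0$, and $\chi_j=\partial a_j$ for $j\geq1$, $j\notin J$, with $a_j\in\mc K$. Adjoin indeterminates $y_j$, $j\in J$, with $\partial y_j=\chi_j$, and let
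$$\hat{\mc K}=\mc K[\,y_j\mid j\in J,\ j>0\,][[y_{-1}]] .$$
We realize the symbol $\psi$ as
$$\psi(k)=a(k)\exp\sum_{j\in J}y_jk^{-j},\qquad a(k)=a_0\exp\sum_{j\geq1,\ j\notin J}a_jk^{-j}.$$

Then $\psi(k)\psi(-k)=a(k)a(-k)$. So $S(k)\in\mc K((k^{-1}))$, and the $t_\epsilon$ become constant series. Since $Xt_\epsilon=0$ and some $t_\epsilon\neq0$, this identification is compatible with $X$. Thus \emph{the coefficients of $S(k)$ are symmetries}. If $N=6$ and $r=\zeta^{\pm1}$, the residue of $w_{12}$ at $k_2=rk_1$ becomes $g_r(k_1)\psi((1+r)k_1)$, where $g_r\neq0$ is a constant series.

Extend $\Psi(k)$ to $\hat{\mc K}$ by $\Psi(k)y_j=B_j\psi(k)$. This agrees with its action on $\psi$ in Section \ref{sec:3}. Define a second derivation by
$$Z(k)f=D_fS(k)\quad(f\in\mc K),\qquad Z(k)y_j=\Res_{k_2=-k}v_j(k,k_2).$$
For $\varphi,\eta\in\mb C((k^{-1}))$ put $\Psi[\varphi]=\Res\varphi(k)\Psi(k)$ and $Z[\eta]=\Res\eta(k)Z(k)$, where residues are taken separately for each power of $y_{-1}$. These are continuous derivations of $\hat{\mc K}$, and they commute with $\partial$.

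\begin{lemma}\label{lem:rel}
There is a non-zero $\mb F$-linear map $\eta\mapsto\Omega_\eta$ from $\mb C((k^{-1}))$ to $\mf a$ such that
\begin{align}
\big[\Psi[\varphi],\Psi[\varphi']\big]&=Z[\varphi(k)\varphi'(-k)]+\sum_{r=\zeta^{\pm1}}\Res g_r(k)\varphi(k)\varphi'(rk)\Psi((1+r)k),\label{eq:r1}\\
\big[\Psi[\varphi],Z[\eta]\big]&=\Psi[\Omega_\eta\varphi],\label{eq:r2}\\
\big[Z[\eta],Z[\eta']\big]&=0.\label{eq:r3}
\end{align}
The sum in \eqref{eq:r1} is absent if $N=2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:exp}, $\Psi_1\Psi_2f$ and $\Psi_2\Psi_1f$ are the two expansions of one series. This series is $f''(\psi_1,\psi_2)+D_fw_{12}$ for $f\in\mc K$, and $v_j$ for $f=y_j$. Its residue at $k_2=-k_1$ is $Z(k_1)f$. Its residue at $k_2=rk_1$ is $g_r(k_1)\Psi((1+r)k_1)f$; for $f=y_j$ this holds because both sides have the same derivative. Now \eqref{eq:r1} follows from \eqref{eq:resthm}.

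By \eqref{eq:small} and \eqref{eq:large}, $\Psi_3S(k)=T|_{k\gg k_3}$ and $Z(k)\psi_3=T|_{k_3\gg k}$. So \eqref{eq:resthm} gives
\begin{equation}\label{eq:freq}
\big[\Psi(k),Z[\eta]\big]u=\Omega_\eta(k)\psi(k),\qquad\Omega_\eta(k)=-\sum_\epsilon\epsilon^{-1}(\eta\, t_\epsilon)(k/\epsilon).
\end{equation}
The map $\Omega$ is $\mb F$-linear, and it is non-zero because some $t_\epsilon\neq0$. The derivation $[\Psi(k),Z[\eta]]-\Omega_\eta(k)\Psi(k)$ commutes with $\partial$ and kills $\mc K$. It sends $y_j$ into $\mc K((k^{-1}))\psi$, where $\partial$ is injective, so it kills $y_j$ too. This proves \eqref{eq:r2}.

Let $G$ be the symmetry $Z[\eta]u$. Since $Z[\eta]\psi/\psi$ has degree at most one, \eqref{eq:freq} shows that $\Omega_\eta-\omega_G$ has degree at most one. By Proposition \ref{prop:poles}(c), $\Omega_\eta$ satisfies the relations defining $\mf a$, up to errors of degree bounded independently of $\eta$. Multiplying $\eta$ by high powers of $k^N$, we see that the errors vanish. So $\Omega_\eta\in\mf a$.

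Finally, apply $\ad Z[\eta]$ to \eqref{eq:r1}. As $\Omega_\eta\in\mf a$, all terms cancel except $[Z[\eta],Z[\varphi(k)\varphi'(-k)]]$. This proves \eqref{eq:r3}.
\end{proof}

\begin{proposition}\label{prop:loop}
The derivation $Z[\eta]$ depends only on $\omega=\Omega_\eta$, and every $\omega\in\mf a$ occurs. Denote this derivation by $Y_\omega$. The $\Psi[\varphi]$ and $Y_\omega$ form a Lie algebra $\mf g=\mb C((k^{-1}))\oplus\mf a$ over $\mb F$, which is a form of $\mf{sl}_2$ if $N=2$, and of $\mf{sl}_3$ if $N=6$.
\end{proposition}

\begin{proof}
Formulas \eqref{eq:r1}--\eqref{eq:r3} define an $\mb F$-bilinear product on pairs $(\varphi,\eta)$. The pairs whose $\mb F$-multiples all act as zero on $\hat{\mc K}$ form an ideal. The quotient $\mf g$ is a Lie algebra over $\mb F$, since the defects of the axioms are $\mb F$-multilinear and act as zero.

Let $(\varphi,\eta)$ lie in this ideal. Then so does $(\omega\varphi,0)$ for some $\omega\neq0$, by \eqref{eq:r2}. Apply its multiples to $u_i$ and set all $y_j=0$. We get $\Res f\omega\varphi\,a\,(\partial^i\psi/\psi)=0$ for all $f\in\mb F$ and $i\geq0$, which forces $\varphi=0$.

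Extend the scalars from $\mb F$ to $\mb C((k^{-1}))$. The space of the $\varphi$ splits into $N$ lines, given by $\varphi\mapsto(\varphi(\epsilon k))_{\epsilon^N=1}$. Let $e_\epsilon$ span these lines. The elements $z_\epsilon=[e_\epsilon,e_{-\epsilon}]$ span the image of the space of the $\eta$. This image is abelian, and it acts on $e_\epsilon$ by the weight $\alpha_\epsilon(\eta)=-\Omega_\eta(\epsilon k)$. If $N=6$ and $r=\zeta^{\pm1}$, then $[e_\epsilon,e_{r\epsilon}]$ is a non-zero multiple of $e_{(1+r)\epsilon}$. All the other brackets of the $e_\epsilon$ vanish.

If $N=2$, then $\alpha_1=-\alpha_{-1}\neq0$, and we get $\mf{sl}_2$. Let $N=6$. Since $[e_{-1},e_\zeta]=0$ and $[e_{-1},[e_1,e_\zeta]]\neq0$, we have $\alpha_\zeta(z_1)\neq0$. The span of $e_\zeta$ and $e_{1+\zeta}$ is stable under $e_{\pm1}$, so $z_1$ has trace zero on it. This gives $\alpha_1(z_1)=-2\alpha_\zeta(z_1)\neq0$. The same holds with $1$ and $\zeta$ interchanged. Hence, after rescaling, the generators $e_1,e_\zeta,e_{-1},e_{-\zeta}$ satisfy the Serre relations of type $A_2$, and we get $\mf{sl}_3$.

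In both cases the center is zero, so $\Omega$ is injective on the image of the space of the $\eta$. It is onto $\mf a$ by comparison of dimensions.
\end{proof}

Put $P_\omega=Y_\omega u$. These are commuting symmetries, by \eqref{eq:r3}. Since $S(k)$ has finite degree, $P_\omega=0$ when $\omega$ has sufficiently negative degree. By \eqref{eq:freq},
\begin{equation}\label{eq:P}
\theta_{P_\omega}=\omega+Y_\omega\psi/\psi,\qquad\deg\,(Y_\omega\psi/\psi)\leq1 .
\end{equation}
Let $\ct$ denote the constant term of a series in $k$. It follows from \eqref{eq:P} that
\begin{equation}\label{eq:deck}
P_\omega=0\quad\Longrightarrow\quad\deg\omega\leq1\ \text{ and }\ Y_\omega y_j=-\ct(k^j\omega).
\end{equation}
Note also that $Y_\omega y_j\in\mc K$ for all $\omega$.

\section{Weakly non-local recursion operators}\label{sec:7}

Let $\mf g_{\mc K}$ and $\mf a_{\mc K}$ be obtained from $\mf g$ and $\mf a$ by allowing series with coefficients in $\mc K$. Then $\mf g_{\mc K}$ is an absolutely simple Lie algebra over $\mb F_{\mc K}=\mc K((k^{-N}))$, of dimension $d=3$ or $8$. Denote its Killing form by $\kappa$. Let $\mf g_{\leq p}$ be the set of pairs $(\varphi,\omega)\in\mf g_{\mc K}$ with both components of degree $\leq p$.

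Let $\ev:\hat{\mc K}\to\mc K$ be the homomorphism which sets all $y_j=0$. For $f\in\hat{\mc K}$, the map $b\mapsto\ev(bf)$ on $\mf g$ extends to a continuous $\mc K$-linear functional $df$ on $\mf g_{\mc K}$. We write a continuous functional as a pair $(U\psi,\ell)$, where $U$ is a pseudodifferential operator and $\ell$ is a functional on $\mf a_{\mc K}$. Its value on $(\varphi,\omega)$ is $\Res\varphi\ev(U\psi)+\ell(\omega)$. In this notation
$$du_i=\big(\partial^i\psi,\ \omega\mapsto\partial^iP_\omega\big),\qquad dy_j=\big(B_j\psi,\ \omega\mapsto Y_\omega y_j\big)\qquad(\omega\in\mf a).$$

Let $W$ be the $\mc K$-span of the $du_i$ and $dy_j$. Let $\partial$ act on both components of a functional. Then $W$ is stable under $\partial$, because $\partial(du_i)=du_{i+1}$ and $\partial(dy_j)=d\chi_j$. Let $\mf m\subset\mf g_{\mc K}$ be the annihilator of $W$. By the chain rule, $\mf m$ is killed by $df$ for every $f\in\hat{\mc K}$.

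\begin{lemma}\label{lem:lattice}
The space $\mf m$ is a Lie algebra over $\mc K$, and $W$ is its annihilator. There is $p$ such that no non-zero element of $W$ vanishes on $\mf g_{\leq p}$, and $\mf g_{\mc K}=\mf m+\mf g_{\leq p}$.
\end{lemma}

\begin{proof}
Let $b=\sum\lambda_ib_i$ and $b'=\sum\lambda'_ib_i$ lie in $\mf m$, where $\{b_i\}$ is the basis of monomials in $\mf g$. For $f\in\hat{\mc K}$,
$$df([b,b'])=\sum_i\lambda'_i\,d(b_if)(b)-\sum_i\lambda_i\,d(b_if)(b')=0,$$
all sums being finite. So $\mf m$ is a Lie algebra.

Suppose that $w=\sum r_idu_i+\sum s_jdy_j$ vanishes on $\mf g_{\leq0}$. Evaluating on $k^{-j}\in\mf a$ and using \eqref{eq:deck}, we get $s_j=0$ for $j\geq j_0$, where $j_0$ is independent of $w$. Evaluating on the $\varphi$, we see that $\sum r_i\partial^i+\sum s_jB_j$ has negative order, so the $s_j$ determine the $r_i$. These $w$ therefore form a finite-dimensional space. For large $p$, none of them except $0$ vanishes on $\mf g_{\leq p}$.

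Thus $W$ embeds in the continuous dual of $\mf g_{\leq p}$, which is a product of copies of $\mc K$. So every linear form on $W$ is given by an element of $\mf g_{\leq p}$, whence $\mf g_{\mc K}=\mf m+\mf g_{\leq p}$. A continuous functional vanishing on $\mf m\cap\mf g_{\leq p}$ agrees on $\mf g_{\leq p}$ with an element of $W$. If it vanishes on $\mf m$, it equals that element.
\end{proof}

\begin{lemma}\label{lem:const}
Let $\mc E\subset\mb F_{\mc K}$ be a closed $\mc K$-subspace which is stable under $\partial$. If $\mc E$ contains a series of degree $e$, then it contains a constant series of degree $e$.
\end{lemma}

\begin{proof}
By successive subtractions we find a monic $f\in\mc E$ of degree $e$, none of whose lower terms has the degree of an element of $\mc E$. Then $\partial f\in\mc E$ must be zero.
\end{proof}

Consider the ring of multipliers
$$\mc A=\{f\in\mb F_{\mc K}\mid f\mf m\subset\mf m\}=\{f\in\mb F_{\mc K}\mid fW\subset W\}.$$
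It is closed and stable under $\partial$. It contains no series $f$ of negative degree, for otherwise $f^idu$ would vanish on $\mf g_{\leq p}$ for large $i$.

\begin{proposition}\label{prop:mult}
There is a non-zero $c_0\in\mb F_{\mc K}$ such that $c_0\,\kappa(\mf m,\mf m)\subset\mc A$. The ring $\mc A$ contains constant series of every sufficiently large degree divisible by $N$. For every constant $f\in\mc A$, the operator $f(R)$ is weakly non-local.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lattice}, for all $b\in\mf g_{\mc K}$ and all $i$ the algebra $\mf m$ contains an element of $k^{Ni}b+\mf g_{\leq p}$. Hence $\mf m$ spans $\mf g_{\mc K}$ over $\mb F_{\mc K}$, and $\kappa(\mf m,\mf m)$ contains series of every large degree divisible by $N$. Let $\mc U$ be the associative $\mc K$-algebra generated by $\ad\mf m$. It preserves $\mf m$. By Burnside's theorem it spans $\mathrm{End}\,\mf g_{\mc K}=M_d(\mb F_{\mc K})$.

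By Razmyslov's theorem ([Raz73]; see [Row80, \S1.4]), there is a multilinear non-commutative polynomial $g(x_1,\dots,x_{d^2},x_1',\dots,x_s')$, alternating in the $x_i$, whose values on $M_d$ are scalars and are not all zero. Its values on $\mc U$ lie in $\mc A$, and one of them, $c_0=g(x,x')$, is non-zero. Left multiplication by $U\in\mc U$ has trace $d\tr U$ on $M_d$. Since $g$ is alternating in $d^2$ variables,
$$d\tr(U)\,c_0=\sum_ig(x_1,\dots,Ux_i,\dots,x_{d^2},x')\in\mc A .$$
Taking $U=\ad b\,\ad b'$ we get the first assertion. The second follows from Lemma \ref{lem:const}.

Let $f\in\mc A$ be constant. Then $f\,du$ is a finite sum $\sum r_idu_i+\sum s_jdy_j$. Comparing first components, we get $f(k)\psi=(\sum r_i\partial^i+\sum s_jB_j)\psi$. Therefore
\begin{equation}\label{eq:R}
f(R)=\sum r_i\partial^i+\sum s_jB_j^++\sum s_j\,\partial^{-1}\circ\gamma_j ,
\end{equation}
which is weakly non-local.
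\end{proof}

\begin{remark}
Comparing second components shows that \eqref{eq:R} sends $P_\omega$ to $P_{f\omega}$, for suitable constants of integration. So these operators generate the hierarchy. One should not expect an operator of order $N$: for the Krichever--Novikov equation the known ones have orders $4$ and $6$ [DS08].
\end{remark}

\section{Compatible Poisson structures}\label{sec:8}

A \emph{Poisson structure} is a skewadjoint $H\in\mc K(\partial)$ whose $\lambda$-bracket satisfies the Jacobi identity [DSK13]. It is preserved by \eqref{eq:main} if
\begin{equation}\label{eq:noether}
X(H)=LH+HL^* .
\end{equation}
For even $n$, the leading terms show that \eqref{eq:noether} has no non-zero solution.

\begin{lemma}\label{lem:jacobi}
A skewadjoint $H\in\mc K(\partial)$ satisfying \eqref{eq:noether} is a Poisson structure.
\end{lemma}

\begin{proof}
Let $\mc J(f,g,h)$ be the defect in the Jacobi identity for the $\lambda$-bracket of $H$. Since $H$ is rational, this is a series in $\lambda,\mu$ in the sense of Section \ref{sec:3}. It is determined by $\mc J_0=\mc J(u,u,u)$, through sesquilinearity and the Leibniz rules [DSK13, Sections 3 and 4]. Equation \eqref{eq:noether} says that $X$ is a derivation of the $\lambda$-bracket. Hence
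$$X\mc J_0=\mc J(F,u,u)+\mc J(u,F,u)+\mc J(u,u,F).$$
If $\mc J_0\neq0$, the top component of the right side is that of $\mc J_0$ multiplied by $\rho^{-n}\big((-\lambda)^n+(-\mu)^n+(\lambda+\mu)^n\big)\neq0$. This is impossible, since $X$ does not raise the degree.
\end{proof}

\begin{lemma}\label{lem:assoc}
Let $H=H_++\sum\alpha_s\partial^{-1}\circ\beta_s$ be skewadjoint, with the $\beta_s$ linearly independent over $\mb C$. Let $\xi,q_s\in\mc K$ satisfy $\partial q_s=\beta_s\xi$. Then $H$ takes $\xi$ to $P=H_+\xi+\sum\alpha_sq_s$.
\end{lemma}

\begin{proof}
Let $H=AB^{-1}$ be a minimal fractional decomposition. Then $B^*H=-A^*$ is a differential operator, so $B^*(\alpha_s)=0$. Thus $B^*\circ\alpha_s=Q_s\partial$ with $Q_s$ differential, and $-A^*=B^*H_++\sum Q_s\circ\beta_s$. It follows that $A^*\xi+B^*P=0$. By the maximal isotropy theorem [CDSK12, Theorem 7.1], this implies $\xi=B\varphi$ and $P=A\varphi$ for some $\varphi\in\mc K$.
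\end{proof}

We now identify $\mf g_{\mc K}$ with its continuous dual by means of the form $(b|b')=N^{-1}\ct\kappa(b,b')$. On $\mf a$ this form is $\ct(\omega\omega')$. The Killing form pairs $e_\epsilon$ with $e_{-\epsilon}$. Hence for $c\in\mb F_{\mc K}$ and functionals $w=(U\psi,\ell)$, $w'=(V\psi,\ell')$ we have
\begin{equation}\label{eq:form}
(cw|w')=\Res c(k)\sigma(k)\,(U\psi)(k)\,(V\psi)(-k)+\sum_i\ell(ck^i)\,\ell'(k^{-i}).
\end{equation}
Here $\sigma\neq0$ is a constant series, which is odd because the form is symmetric. The index $i$ runs over the integers coprime to $N$, and the sum is finite. By \eqref{eq:form}, the form satisfies the Leibniz rule for $\partial$.

\begin{lemma}\label{lem:c}
There is a non-zero $c\in\mb F$ such that $(cW|W)=0$.
\end{lemma}

\begin{proof}
The degrees of the non-zero elements of $c_0^{-1}\mc A$ are bounded below. So there is a non-zero $c_1\in\mb F_{\mc K}$ with $\ct(c_1c_0^{-1}\mc A)=0$. By Proposition \ref{prop:mult}, $(c_1\mf m|\mf m)=0$, that is, $c_1\mf m\subset W$.

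By Lemma \ref{lem:lattice}, $c_1\mf m+\mf g_{\leq q}=\mf g_{\mc K}$ for large $q$, and $W\cap\mf g_{\leq q}$ is finite-dimensional over $\mc K$. Hence the $\mc A$-module $W/c_1\mf m$ is finite-dimensional. It is killed by some non-zero $c_2\in\mc A$, because $\mc A$ is infinite-dimensional. Then $(c_2/c_1)W\subset\mf m$. So the space of all $c\in\mb F_{\mc K}$ with $(cW|W)=0$ is non-zero. It is closed and stable under $\partial$, and Lemma \ref{lem:const} applies.
\end{proof}

For $c$ as in Lemma \ref{lem:c}, define the operator $H_c$ by
$$H_c\,\psi^*(k)=c(k)\sigma(k)\psi(-k).$$
Both sides lie in $\mc K((k^{-1}))\psi^{-1}$. For $\omega\in\mf a$ put $h_\omega=\sum_{j\in J}\ct(k^{-j}\omega)\,\chi_j$, which is a finite sum.

\begin{proposition}\label{prop:poisson}
The operator $H_c$ is a weakly non-local Poisson structure preserved by \eqref{eq:main}. It takes $\delta h_\omega/\delta u$ to $P_{c\omega}$ for every $\omega\in\mf a$.
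\end{proposition}

\begin{proof}
Applying $X$ to the definition and using \eqref{eq:dual}, we get \eqref{eq:noether}. By \eqref{eq:dual}, the first term of \eqref{eq:form} equals $\res(UH_c^*V^*)$. It is symmetric in $U$ and $V$, so $H_c^*=-H_c$. Hence Lemma \ref{lem:c}, with $w=du$, gives
\begin{equation}\label{eq:HW}
\res(H_cV^*)=\sum_iP_{ck^i}\,\ell'(k^{-i})\qquad\text{for all }(V\psi,\ell')\in W .
\end{equation}
Take here the elements $du_q$, $q\geq0$. By \eqref{eq:tail},
\begin{equation}\label{eq:H}
(H_c)_-=\sum_iP_{ck^i}\,\partial^{-1}\circ P_{k^{-i}} .
\end{equation}
The sum is finite. So $H_c$ is weakly non-local, and it is a Poisson structure by Lemma \ref{lem:jacobi}.

Next, take $dy_j$ in \eqref{eq:HW}. For $\eta\in\mf a$ put $q_j(\eta)=Y_\eta y_j-B_j^+P_\eta$. Then
\begin{equation}\label{eq:q}
\partial q_j(\eta)=\gamma_jP_\eta .
\end{equation}
We have $B_j^*=(B_j^+)^*-\gamma_j\partial^{-1}$ and $\res(H_c\circ\gamma_j\partial^{-1})=(H_c)_+\gamma_j$. So \eqref{eq:HW} and \eqref{eq:H} give
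$$(H_c)_+\gamma_j+\sum_iP_{ck^i}\,q_j(k^{-i})=0 .$$
Put $\xi=\delta h_\omega/\delta u$ and $q(\eta)=\sum_{j\in J}\ct(k^{-j}\omega)\,q_j(\eta)+\ct(\omega\eta)$. Then $\partial q(\eta)=P_\eta\xi$, and
$$(H_c)_+\xi+\sum_iP_{ck^i}\,q(k^{-i})=\sum_i\ct(k^{-i}\omega)P_{ck^i}=P_{c\omega}.$$
By \eqref{eq:deck}, $q(\eta)=0$ whenever $P_\eta=0$. So $q(\eta)$ is a linear function of $P_\eta$. We may therefore rewrite \eqref{eq:H} and the last identity in a basis $\{\beta_s\}$ of the span of the $P_{k^{-i}}$ that occur, and apply Lemma \ref{lem:assoc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Use Proposition \ref{prop:deg} if the equation is degenerate, and Proposition \ref{prop:mult} if it is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
By Lemma \ref{lem:bounded}, the equation is non-degenerate. Choose a constant $f\in\mc A$ of positive degree, and put $\mc R=f(R)$. Then $(i)$ holds by Proposition \ref{prop:mult}.

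Choose $c$ as in Lemma \ref{lem:c}, and put $H=H_c$. Since $fW\subset W$, the series $cf$ has the same property, and $H_{cf}=\mc RH$. Both operators are weakly non-local Poisson structures preserved by \eqref{eq:main}, by Proposition \ref{prop:poisson}. Their linear combinations are Poisson structures by Lemma \ref{lem:jacobi}. This proves $(ii)$.

By Proposition \ref{prop:poles}(c), $\omega_F\in\mf a$. Put
$$P_j=P_{f^j\omega_F},\qquad h_j=h_{c^{-1}f^j\omega_F}\qquad(j\geq0).$$
By Proposition \ref{prop:poisson}, $H$ takes $\delta h_j/\delta u$ to $P_j$, and $\mc RH$ takes it to $P_{j+1}$. The $P_j$ commute by \eqref{eq:r3}. By \eqref{eq:P}, $P_j$ has order $n+j\deg f$, and $F-P_0$ has order at most one.

The $\int h_j$ are conserved by Lemma \ref{lem:theta}(a), and they are in involution by \eqref{eq:q}. Finally, write $H=AB^{-1}$. The elements to which $H$ takes $0$ form the finite-dimensional space $A(\mathrm{Ker}\,B)$. Since the $P_j$ are linearly independent, the $\delta h_j/\delta u$, and hence the $\int h_j$, span an infinite-dimensional space. This proves $(iii)$.
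\end{proof}

\begin{thebibliography}{CDSK12}

\bibitem[Ab21]{Ab21} R. Abedin, \emph{Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, arXiv:2107.10722.

\bibitem[BM16]{BM16} A. H. Bilge, E. Mizrahi, \emph{On the classifications of scalar evolution equations with non-constant separant}, arXiv:1605.01173.

\bibitem[BSW98]{BSW98} F. Beukers, J. A. Sanders, J. P. Wang, \emph{One symmetry does not imply integrability}, J. Differential Equations 146 (1998).

\bibitem[Car17]{Car17} S. Carpentier, \emph{A sufficient condition for a rational differential operator to generate an integrable system}, Jpn. J. Math. 12 (2017).

\bibitem[CDSK12]{CDSK12} S. Carpentier, A. De Sole, V. G. Kac, \emph{Rational matrix pseudodifferential operators}, arXiv preprint (2012); Selecta Math. 20 (2014).

\bibitem[Dic03]{Dic03} L. A. Dickey, \emph{Soliton equations and Hamiltonian systems}, 2nd ed., World Scientific, 2003.

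\bibitem[DJKM82]{DJKM82} E. Date, M. Jimbo, M. Kashiwara, T. Miwa, \emph{Transformation groups for soliton equations: Euclidean Lie algebras and reduction of the KP hierarchy}, Publ. RIMS 18 (1982).

\bibitem[DS08]{DS08} D. K. Demskoi, V. V. Sokolov, \emph{On recursion operators for elliptic models}, Nonlinearity 21 (2008).

\bibitem[DSK13]{DSK13} A. De Sole, V. G. Kac, \emph{Non-local Poisson structures and applications to the theory of integrable systems}, Jpn. J. Math. 8 (2013); arXiv:1302.0148.

\bibitem[Gab81]{Gab81} O. Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).

\bibitem[IS80]{IS80} N. H. Ibragimov, A. B. Shabat, \emph{Infinite Lie--B\"acklund algebras}, Funct. Anal. Appl. 14 (1980).

\bibitem[Lec53]{Lec53} C. Lech, \emph{A note on recurring series}, Ark. Mat. 2 (1953).

\bibitem[Mag78]{Mag78} F. Magri, \emph{A simple model of the integrable Hamiltonian equation}, J. Math. Phys. 19 (1978).

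\bibitem[MN01]{MN01} A. Ya. Maltsev, S. P. Novikov, \emph{On the local systems Hamiltonian in the weakly non-local Poisson brackets}, Physica D 156 (2001).

\bibitem[MS12]{MS12} A. G. Meshkov, V. V. Sokolov, \emph{Integrable evolution equations with constant separant}, Ufa Math. J. 4 (2012); arXiv:1302.6010.

\bibitem[MSS91]{MSS91} A. V. Mikhailov, A. B. Shabat, V. V. Sokolov, \emph{The symmetry approach to classification of integrable equations}, in: What is integrability?, Springer, 1991.

\bibitem[Olv77]{Olv77} P. J. Olver, \emph{Evolution equations possessing infinitely many symmetries}, J. Math. Phys. 18 (1977).

\bibitem[Ost92]{Ost92} V. Ostapenko, \emph{Endomorphisms of lattices of a Lie algebra over formal power series field}, C. R. Acad. Sci. Paris S\'er. I 315 (1992).

\bibitem[Raz73]{Raz73} Yu. P. Razmyslov, \emph{On a problem of Kaplansky}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

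\bibitem[Row80]{Row80} L. H. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[Ser05]{Ser05} A. Sergyeyev, \emph{Why nonlocal recursion operators produce local symmetries: new results and applications}, J. Phys. A 38 (2005).

\bibitem[SW98]{SW98} J. A. Sanders, J. P. Wang, \emph{On the integrability of homogeneous scalar evolution equations}, J. Differential Equations 147 (1998).

\bibitem[ZS80]{ZS80} V. E. Zakharov, E. I. Schulman, \emph{Degenerative dispersion laws, motion invariants and kinetic equations}, Physica D 1 (1980).

\end{thebibliography}

\end{document}
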